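# Variational inference and posterior sampling for sparse regression from $O(k\log(d/k))$ observations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bayesian linear regression with a Gaussian design and an arbitrary product prior. Suppose that the sample size exceeds a constant multiple of an effective dimension of the prior, plus a polylogarithmic term. We show that a two-temperature version of the $\alpha$-variational objective then has a stationary point that can be found in polynomial time. Its value equals the log evidence up to a logarithmic error, and its mean approximates the posterior mean. We use it to sample from the posterior in total variation. For spike-and-slab priors with expected sparsity $k$ and Gaussian or Laplace slabs, $n\gtrsim k\log(ed/k)+\mathrm{polylog}$ observations suffice at any signal-to-noise ratio. The best previous bound was $n\gtrsim k^{3/2}\log^2d+k\log^3d$. This answers a question of Kumar, Sarkar, Tian and Zhu.

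## 1. Introduction

Yang, Pati and Bhattacharya [1] asked whether variational approximations are as accurate as the posterior they replace. For spike-and-slab regression, they proved that the global optimizer of a tempered variational objective converges at a near-minimax rate once $n\gg k\log d$. The objective is nonconvex, however, and a convergence rate does not show that the approximation reproduces the posterior. We address the question that remains: can posterior inference be carried out in polynomial time at this sample size?

The model is
$$y=X\theta+\sigma\xi\in\mathbb R^n,\qquad X_{ij}\sim N(0,1/n),\qquad \xi\sim N(0,I_n),\qquad \theta\sim p=\textstyle\bigotimes_{j=1}^dp_j,$$
with all variables independent. Let $\phi_s$ denote the $N(0,s^2I)$ density in any dimension. The evidence is $Z=\int\phi_\sigma(y-X\theta)\,p(d\theta)$, and $\pi$ denotes the posterior.

### Previous results

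**Variational inference.**

- The rates in [1] and in Ray and Szabó [2] concern global optimizers. Huang, Zhang and Zhang [3] treat computed solutions, conditionally on a small optimization gap.
- Celentano, Fan, Lin and Mei [4] analyze and optimize the Thouless–Anderson–Palmer (TAP) free energy when $n\asymp d$ and the prior is fixed. Their errors are $o(d)$.
- Liu and Yu [5] obtain an $O_P(1)$ free-energy error for the uniform prior on a sphere.

**Sampling from spike-and-slab posteriors.**

- Yang, Wainwright and Jordan [6] need a very high or very low signal-to-noise ratio.
- Montanari and Wu [7] need $n\gtrsim d$.
- For Gaussian slabs at any noise level, Kumar, Sarkar, Tian and Zhu obtained $n\gtrsim k^3\log^3d$ in [8] and $n\gtrsim k^{3/2}\log^2d+k\log^3d$ in [9].

The paper [9] asks whether $n\gtrsim k\log d$ suffices. The paper [8] asks which other slabs can be handled; its result for Laplace slabs requires $\sigma\lesssim1/k$.

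### Results

For a prior $p_j$ on $\mathbb R$ and $s>0$, consider the *scalar experiment* $h=\theta+su$, where $\theta\sim p_j$ and $u\sim N(0,1)$. Let $\nu_h$ be its posterior, with mean $m$ and variance $s^2v$. Put
$$\eta=\frac{\theta-m}{s},\qquad K(\lambda)=\log\int e^{\lambda(x-m)/s}\,\nu_h(dx).$$
The *effective dimension* of the prior is $\kappa=\sum_j\kappa(p_j)$, where
$$\kappa(p_j)=\sup_{s>0}\max\Big\{\mathbb Ev,\ \sup_{0<|\lambda|\le1/20}2\lambda^{-2}\,\mathbb EK(\lambda\eta)\Big\}.$$

Let $b=b(s)=1-n^{-1}\sum_j\mathbb Ev_j$. For a product measure $q$ with mean $m$, define
$$F_s(q)=-\frac{|y-Xm|^2}{2bs^2}-\frac{\sum_j\operatorname{Var}_q\theta_j}{2s^2}-\mathrm{KL}(q\|p)+\frac{n(1-b)}2-\frac n2\log(2\pi s^2).$$
For unit-norm columns, the $\alpha$-variational objective of [1] has the same first three terms, but with one temperature shared by the first two. Using two temperatures is a form of the TAP correction [10].

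**Theorem 1.** There is an absolute constant $C$ with the following property. Let each $p_j$ be supported in $[-B,B]$. Let $\varepsilon\in(0,1/2)$ and $N=nd\log(3+B/\sigma)/\varepsilon$, and suppose that
$$n\ge C(\kappa+\log^3N).$$
Then randomized algorithms running in time $N^C$ achieve the following.

(a) With probability at least $1-\varepsilon$, the first returns $s$ and a stationary point $\hat q$ of $F_s$, with mean $\hat m$, such that
$$|F_s(\hat q)-\log Z|\le C\log N,$$
$$\big|\hat m-\mathbb E[\theta\mid X,y]\big|^2\le C\sigma^2\sqrt{\kappa+\log^3N}\,\log N+\varepsilon B^2.$$

(b) With probability at least $1-\varepsilon$ over $(X,y)$, the output law of the second is within $\varepsilon$ of $\pi$ in total variation.

As in [8], we use real arithmetic and treat scalar integration and sampling as unit operations. Here these are integrals and draws in the scalar experiment.

**Theorem 2.** Every prior has $\kappa(p_j)\le C$. If $p_j=(1-q)\delta_0+q\mu$, then $\kappa(p_j)\le Cq\log^{3/2}(e/q)$. If $\mu$ is also symmetric and log-concave, then $\kappa(p_j)\le Cq\log(e/q)$.

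**Corollary 3.** Let $p_j=(1-q_j)\delta_0+q_j\mu$, where $\mu$ is standard Gaussian or Laplace, and let $k=\sum_jq_j$. The conclusion of Theorem 1(b) holds in time polynomial in $n$, $d$, $1/\varepsilon$ and $\log(3+1/\sigma)$ whenever
$$n\ge C\Big(k\log\frac{ed}k+\log^3\frac{d\log(3+1/\sigma)}\varepsilon\Big).$$

*Proof.* Condition $\mu$ on $[-B,B]$ with $B=C\log(d/\varepsilon)$. This preserves symmetry and log-concavity, and changes the joint law of $(\theta,X,y)$ by at most $\varepsilon^2/8$ in total variation. Theorem 2 and concavity give $\kappa\le Ck\log(ed/k)$. Theorem 1, with accuracy $\varepsilon^2/8$, makes the expected total variation error at most $\varepsilon^2$. Apply Markov's inequality. ∎

Thus $n\gtrsim k\log d$ suffices for all $k\ge\log^2d$, even when $\varepsilon$ is polynomially small and $\sigma$ is exponentially small in $d$. For an arbitrary bounded slab, the leading term becomes $k\log^{3/2}(ed/k)$.

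The results assume a Gaussian design and a correctly specified prior, as do the bounds quoted from [8, 9]. They are not uniform over a fixed true parameter, unlike [1]. The running time is a polynomial of large degree. Section 8 explains the barrier to a smaller sample size.

### Method and credit

We count stationary points with the Kac–Rice formula. After reweighting, a stationary point looks like $d$ independent scalar experiments, up to a polynomial factor. It follows that no stationary point lies near the boundary of an explicit typical region. A topological argument then lets us follow stationary points from very noisy data to the observed data. A two-replica count compares $F_s$ with $\log Z$. Finally, a branching process turns evidence estimates accurate to a polynomial factor into a sampler.

Several ingredients have precedents:

- Kac–Rice and Gaussian comparison were applied to TAP landscapes in [11, 12].
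- Moment computations conditional on an approximate TAP solution appear in [13].
- A TAP proxy drives the spin-glass sampler of [14].
- The last step adapts ideas of Sinclair and Jerrum [15] and of Aldous and Vazirani [16].

## 2. Conventions and scalar estimates

Rescale so that $\sigma=1$. Fix a small absolute constant $\delta>0$ and a large absolute constant $A$, and set
$$\Lambda=A\log N,\qquad\bar\kappa=\kappa+\Lambda^3.$$
By enlarging the constant in Theorem 1, we may assume $\bar\kappa\le\delta^4n$. In particular $1-\delta\le b\le1$.

In the proofs, $c$ and $C$ are positive constants independent of $\delta$ and $A$, and "poly" denotes a quantity at most $N^C$. A quantity is *negligible* if it is at most $\mathrm{poly}\cdot e^{-c\Lambda}$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. A large choice of $A$ makes every negligible quantity below smaller than $N^{-10}$.

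In the scalar experiment, let $\rho$ be the density of $h$. We have $\partial_hm=v$ and $K''(\lambda)=v(h+s\lambda)$. Write $w=(x-h)/s$ and define
$$M=\log\frac{2\int(1+w^2)^{-1}p_j(dx)}{\int e^{-w^2/2}p_j(dx)}.$$
Integrating over $h$, and using $e^{-w^2/4}\le2/(1+w^2)$, gives
$$\mathbb Ee^M=\sqrt{2\pi},\qquad\int e^{w^2/4}d\nu_h\le e^M.\tag{1}$$
Jensen's inequality and the usual sub-Gaussian bound now give
$$v+(m-h)^2/s^2\le4M,\qquad\eta^2\le2u^2+8M,\qquad0\le K(\lambda)\le C(1+M)\lambda^2.\tag{2}$$

Differentiating under the integrals shows that, for $\partial\in\{s\partial_h,s\partial_s\}$,
$$|\partial M|\le C(1+M),\qquad|\partial v|+\big|\partial\big((m-h)/s\big)\big|\le C(1+M)^2.\tag{3}$$
Indeed, the numerator in $M$ has bounded logarithmic derivatives, and the other derivatives are polynomials in the first four $\nu_h$-moments of $w$. Taking expectations gives $|sb'(s)|\le Cd$.

Letting $\lambda\to0$ in the definition of $\kappa(p_j)$ and using Fatou's lemma, we obtain
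$$\mathbb E\eta^2=\mathbb Ev\le\kappa(p_j),\qquad\mathbb Ev\eta^2=\mathbb Ev^2\le\kappa(p_j).$$
Since $\partial_u\eta=-v$, Gaussian integration by parts gives $\mathbb Eu\eta=-\mathbb Ev$ and $\mathbb Eu^2\eta^2=\mathbb E\eta^2-2\mathbb Eu\eta v$. Hence $\mathbb Eu^2\eta^2\le6\kappa(p_j)$.

For vectors $\theta,h\in\mathbb R^d$, define $u=(h-\theta)/s$, $m$, $v$, $\eta$, $M$ and $K$ coordinatewise, and let $\nu_h$ be the product of the scalar posteriors. Put
$$S=\langle u,\eta\rangle+n(1-b).$$
For a *level* $a\in[1,2]$, consider the conditions

- **(T1)** $\max_j(u_j^2+M_j)\le a\Lambda$;
- **(T2)** $\sum_j(\eta_j^2+v_j+v_j^2+v_j\eta_j^2)\le a\delta n$;
- **(T3)** $|S|+\big|\sum_jv_j-n(1-b)\big|\le a\delta n/\Lambda$.

With $C_1$ a large absolute constant, we also use the overlap condition

- **(O)** $\sum_jK_j(\lambda\eta_j)\le C_1\bar\kappa\lambda^2$ for all $\lambda\in n^{-1}\mathbb Z$ with $|\lambda|\le1/20$.

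**Lemma 4.** In $d$ independent scalar experiments, the following hold.

(i) W.o.p., (T1)–(T3) hold at level 1, and (O) holds.

(ii) $\mathbb E\big[e^{20S^2/n};\ \text{(T1), (T3) at level 2}\big]\le C$.

(iii) Fix $(\theta,h)$ satisfying (O). Draw $\theta'\sim\nu_h$ and put $\Omega=\langle\eta,\eta'\rangle$. Then
$$\mathbb E\big[e^{4\Omega^2/n}+e^{4|\Omega|/\sqrt{\bar\kappa}};\ |\Omega|\le2\delta n\big]\le C.$$

*Proof.* By (1), (T1) holds w.o.p. In each sum below, truncate the $j$th random term to the event $u_j^2+M_j\le2\Lambda$. This changes the means negligibly.

The terms in (T2), and the terms $K_j(\lambda\eta_j)/\lambda^2$, then lie in $[0,C\Lambda^2]$. Their means sum to at most $4\kappa$. By Chernoff's bound, these sums are at most $C\bar\kappa$ w.o.p.

The two sums in (T3) are centered before truncation, have terms bounded by $C\Lambda$, and have variances at most $6\kappa$. For $r\le2\delta n/\Lambda$, Bernstein's inequality bounds the probability that either exceeds $r$ in absolute value by $Ce^{-cr^2/(\delta n)}$. This proves (i) and, for small $\delta$, (ii).

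For (iii), rounding $\lambda$ toward zero in (O) gives
$$\mathbb E[e^{\lambda\Omega};\,|\Omega|\le2\delta n]\le e^{1+C_1\bar\kappa\lambda^2}\qquad(|\lambda|\le1/20).$$
The choice $\lambda=\pm4/\sqrt{\bar\kappa}$ handles the second term. The choice $\lambda=\pm r/(40\delta n)$ gives $\mathbb P(r\le|\Omega|\le2\delta n)\le Ce^{-r^2/(50\delta n)}$, which handles the first. ∎

## 3. The variational equations

Draw an independent $g\sim N(0,I_n)$. For $t\ge0$, let $Y=y+g\sinh t$. Then $(\theta,X,Y)$ follows the regression model with noise level $\sigma_t=\cosh t$.

A *solution at $(t,s)$* is a vector $h\in\mathbb R^d$ satisfying
$$G(h):=h-m(h)-X^\top z=0,\qquad z:=\frac{Y-Xm(h)}b.\tag{4}$$
At $t=0$, these are the stationarity equations of $F_s$, with $q=\nu_h$.

Write $V=\operatorname{diag}(v_j)$ and $E=X^\top X/b-I$. The Jacobian of $G$ is $I+EV$. It has the same determinant as
$$H=I+V^{1/2}EV^{1/2}.$$

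Put $\gamma=(nd)^{-2}$. A solution is *balanced* if $\big||z|^2/(ns^2)-1\big|\le\gamma$. It is *admissible* if it is balanced and
$$\|X\|_F^2\le2d,\quad\sigma_t\le2s,\quad\max_jM_j\le2\Lambda,\quad\sum_jv_j^2\le2\delta n,\quad H\succeq\frac\delta{2\Lambda}I.$$
Admissibility can be checked without knowing $\theta$.

Next put $\alpha=\sigma_t^2/s^2$ and $\Delta=\alpha+|\eta|^2/n-1$. A solution is *$a$-typical for $\theta$* if it is balanced, $\|X\|_F^2\le2d$, conditions (T1)–(T3) hold at level $a$, and

- **(T4)** $|\Delta|\le a/20$;
- **(T5)** $H\succeq\frac\delta{a\Lambda}I$.

A 2-typical solution is admissible, and it has $0.8\le\alpha\le1.1$ and $v_j\le8\Lambda$. Unless stated otherwise, typicality refers to the true $\theta$.

Define the *weight*
$$R(h)=\frac{e^{n(1-b)}}{(2\pi es^2)^{n/2}}\prod_j\frac{\rho_j(h_j)}{\phi_s(h_j-m_j)}.$$
The logarithm of the $j$th factor is $-\mathrm{KL}(\nu_{h_j}\|p_j)-v_j/2$. Therefore a balanced solution at $t=0$ satisfies
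$$|\log R(h)-F_s(\nu_h)|\le n\gamma\le1.\tag{5}$$

## 4. Counting solutions

Fix $(t,s)$ throughout this section.

### 4.1 The Kac–Rice formula

For a balanced vector $z$, define a reference law $\mathbb P_z$ as follows. Draw the $h_j\sim\rho_j$ independently. Draw $X$ conditionally on $X^\top z=h-m$, and set $Y=Xm+bz$. Given these variables, draw $\theta,\theta'$ independently from $\nu_h$.

Under $\mathbb P_z$, both $(\theta,h)$ and $(\theta',h)$ follow the scalar experiments. In an orthonormal basis starting with $z/|z|$, the first row of $X$ is $(h-m)^\top/|z|$. The remaining rows form a matrix $X^\perp$ with i.i.d. $N(0,1/n)$ entries, independent of $(h,\theta,\theta')$. Let
$$\mathcal D=\mathbf 1\{h\text{ admissible}\}\;b^ne^{n(1-b)}\det H.$$

**Lemma 5.** For every Borel function $\Psi(X,Y,h)\ge0$,
$$\mathbb E_X\int dY\sum_{h\text{ admissible}}R(h)\Psi\le C\sup_z\mathbb E_z[\mathcal D\Psi].$$

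*Proof.* We use the Kac–Rice formula [17]. Here it is the area formula for the map $(h,z,X^\perp)\mapsto(X,Y)$, so it holds for all nonnegative Borel weights. The substitution $Y=Xm+bz$ contributes $b^n$, and $X^\top z$ has density $\phi_{|z|/\sqrt n}$. The left side therefore equals
$$\iint b^n\phi_{|z|/\sqrt n}(h-m)\,R(h)\,\mathbb E\big[\mathbf 1_{\rm adm}\det H\cdot\Psi\,\big|\,X^\top z=h-m\big]\,dh\,dz.$$
For admissible solutions, $|h-m|^2\le8d\Lambda s^2$, so $\phi_{|z|/\sqrt n}(h-m)\le C\phi_s(h-m)$. The set of balanced $z$ lies in a ball of volume at most $C(2\pi es^2)^{n/2}$. Now insert the definition of $R$. ∎

### 4.2 The determinant

Let $\Gamma$ denote an $(n-1)\times d$ standard Gaussian matrix.

**Lemma 6.** Fix $h$ and $z$. Suppose $X^\perp=\Gamma T/\sqrt n$, where $T$ is deterministic and $\operatorname{rank}(T-I)\le2$. Then $\mathbb E\mathcal D^2\le\mathrm{poly}$.

*Proof.* We may assume $\sum_jv_j^2\le2\delta n$. First consider
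$$H_0=I-V+V^{1/2}\Gamma^\top\Gamma V^{1/2}/(bn).$$
Writing $D_J=\det(\Gamma_J^\top\Gamma_J)$ for a set $J$ of columns, we have
$$\det H_0=\sum_JD_J\prod_{j\notin J}(1-v_j)\prod_{j\in J}\frac{v_j}{bn}.$$

Let $n'=n-1$, and let $(n')_r$ denote a falling factorial. Suppose $|J|,|J'|\le n'$; larger minors vanish. Apply Gram–Schmidt to the columns in $J\cap J'$ first. This expresses both minors as products of chi-square variables and gives
$$\frac{\mathbb ED_JD_{J'}}{(n')_{|J|}(n')_{|J'|}}=\prod_{i=0}^{|J\cap J'|-1}\frac{n'-i+2}{n'-i}=\sum_{U\subseteq J\cap J'}\frac{(|U|+1)!}{(n')_{|U|}}.$$
The last equality is the Chu–Vandermonde identity. Consequently
$$\mathbb E(\det H_0)^2=\sum_{|U|\le n'}\frac{(|U|+1)!}{(n')_{|U|}}\Big(\prod_{j\in U}v_j^2\Big)I_U^2,$$
where, with $[\zeta^{n'}]$ denoting coefficient extraction,
$$\begin{aligned}I_U&=\sum_{J\supseteq U}\frac{(n')_{|J|}}{(bn)^{|J|}}\prod_{j\notin J}(1-v_j)\prod_{j\in J\setminus U}v_j\\&=\frac{n'!}{(bn)^{n'}}\,[\zeta^{n'}]\Big(\zeta^{|U|}e^{bn\zeta}\prod_{j\notin U}(1-v_j+v_j\zeta)\Big).\end{aligned}$$

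On the circle $|\zeta|=1$,
$$|1-v+v\zeta|^2=1-2v(1-v)(1-\operatorname{Re}\zeta)\le e^{2v^2(1-\operatorname{Re}\zeta)}.$$
Since $\sum_jv_j^2\le bn$, Cauchy's estimate and Stirling's formula give
$$|I_U|\le n'!\,(bn)^{-n'}e^{bn}\le C\sqrt n\,b^{-n}e^{-n(1-b)}.$$
Also $(n')_r\ge(n'/e)^r$ and $\sum_{|U|=r}\prod_{j\in U}v_j^2\le(2\delta n)^r/r!$. Summing over $r$ yields
$$\mathbb E\big(b^ne^{n(1-b)}\det H_0\big)^2\le Cn.\tag{6}$$

Now $H-H_0$ has rank at most 5. On the admissible event, $H\succ0$ and $\|H\|\le\mathrm{poly}$. With eigenvalues in increasing order, interlacing gives $\det H\le\mathrm{poly}\cdot\prod_{i>5}\lambda_i(H_0)$, and these factors are positive.

One of the six shifts $r\in\{0,1/d,\dots,5/d\}$ satisfies $|\lambda_i(H_0)+r|\ge1/(2d)$ for all $i\le5$. Hence
$$\det H\le\mathrm{poly}\cdot\max_r|\det(H_0+rI)|.$$
The matrix $(H_0+rI)/(1+r)$ is $H_0$ with $V$ replaced by $V/(1+r)$, and $(1+r)^d\le e^5$. Apply (6) to each shift. ∎

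### 4.3 The likelihood

Define
$$\ell(\theta)=\frac{\phi_{\sigma_t}(Y-X\theta)}{R(h)}\,\frac{dp}{d\nu_h}(\theta),$$
so that
$$\phi_{\sigma_t}(Y-X\theta)\,p(d\theta)=R(h)\,\ell(\theta)\,\nu_h(d\theta).\tag{7}$$

**Lemma 7.** Suppose $(\theta,h)$ and $(\theta',h)$ satisfy (T1)–(T4) at level 2, and put $\Omega=\langle\eta,\eta'\rangle$. Averaging over $X^\perp$ under $\mathbb P_z$,
$$\mathbb E\ell(\theta)\le Ce^{5S^2/n-n\Delta^2/10},\qquad\mathbb E\ell(\theta)\ell(\theta')\le Ce^{(5S^2+5S'^2+\Omega^2)/n}.$$
Tilting by $\ell(\theta)$ gives $X^\perp$ the law of $\Gamma T/\sqrt n$, where
$$T=\big(I+\eta\eta^\top/(\alpha n)\big)^{-1/2}.$$
Tilting by $\ell(\theta)\ell(\theta')$ does the same with $\eta\eta^\top+\eta'\eta'^\top$ in place of $\eta\eta^\top$.

*Proof.* Since $h-m=s(u+\eta)$ and $Y-X\theta=bz-sX\eta$,
$$\log\ell=-S-\frac{|\eta|^2}2+\frac n2(1-\log\alpha)-\frac{|bz/s-X\eta|^2}{2\alpha}.$$
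By balance, the squared component of $bz/s-X\eta$ along $z$ is
$$\frac{(nb-\langle u+\eta,\eta\rangle)^2}n+O(1)=\frac{(n\alpha-n\Delta-S)^2}n+O(1).$$
Expanding this square cancels the term $-S$ and leaves
$$\log\ell=\frac n2(\Delta-\log\alpha)-\frac{(n\Delta+S)^2}{2\alpha n}-\frac{|X^\perp\eta|^2}{2\alpha}+O(1).$$
The $O(1)$ term does not depend on $X^\perp$, which proves the statements about tilting.

We have $\mathbb Ee^{-|X^\perp\eta|^2/(2\alpha)}=((1+\Delta)/\alpha)^{-(n-1)/2}$. Therefore
$$\log\mathbb E\ell=\frac n2\big(\Delta-\log(1+\Delta)\big)-\frac{(n\Delta+S)^2}{2\alpha n}+O(1).$$
For $|\Delta|\le0.1$, the first term is at most $0.3n\Delta^2$. The first bound follows from $\alpha\le1.1$ and $(n\Delta+S)^2\ge0.9n^2\Delta^2-9S^2$.

The corresponding two-dimensional Gaussian integral gives
$$\frac{\mathbb E\ell(\theta)\ell(\theta')}{\mathbb E\ell(\theta)\,\mathbb E\ell(\theta')}=\Big(1-\frac{\Omega^2}{n^2(1+\Delta)(1+\Delta')}\Big)^{-(n-1)/2}\le e^{\Omega^2/n},$$
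because $|\Omega|\le2\delta n$. ∎

### 4.4 The Hessian

Individual $v_j$ can be of order $\Lambda$, so $H$ need not be close to $I$. The next proof relies on a cancellation between $\sum_jv_j/n$ and $1-b$.

**Lemma 8.** Suppose $(\theta,h)$ satisfies (T1)–(T4) at level 2. Under the law of $X^\perp$ tilted by $\ell(\theta)$, condition (T5) holds at level 1 w.o.p.

*Proof.* Put $D=TV^{1/2}$ and $\beta=V^{1/2}\eta/\sqrt{\alpha n}$. By (T2), $|\beta|^2\le3\delta$. For a unit vector $x$, put $r=|Dx|$. Then $|V^{1/2}x|^2\le r^2+\langle\beta,x\rangle^2$. Drop the first row of $X$ and use $w^2/b\ge2rw-br^2$ to get
$$x^\top Hx\ge1-(1+b)r^2-\langle\beta,x\rangle^2+2r|\Gamma Dx|/\sqrt n.$$

Gordon's inequality [18] states that, for continuous $\psi$ and $w$ on a compact set and independent standard Gaussian vectors $g_1,g_2$,
$$\mathbb P\big(\min_x[\psi(x)+|\Gamma w(x)|]<c\big)\le2\,\mathbb P\big(\min_x[\psi(x)+|g_1||w(x)|-\langle g_2,w(x)\rangle]\le c\big).$$
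Apply it with $w(x)=2rDx/\sqrt n$, and put $f=D^\top g_2/\sqrt n$. The expression on the right becomes
$$|x-rf|^2-\langle\beta,x\rangle^2+r^2\big(2|g_1|/\sqrt n-1-b-|f|^2\big).\tag{8}$$

The matrix $DD^\top$ has trace at most $\sum_jv_j$, squared Frobenius norm at most $2\delta n$, and norm at most $8\Lambda$. Use the tail bounds for Gaussian linear and quadratic forms, together with (T3) and $\Lambda^3\le\delta^4n$. They show that, w.o.p.,
$$\frac{|g_1|}{\sqrt n}\ge1-\frac\delta\Lambda,\qquad|f|^2\le1-b+\frac{3\delta}\Lambda,\qquad|Df|\le\frac12,\qquad\langle\beta,f\rangle^2\le\frac\delta\Lambda.$$

Write $\chi=|x-rf|$. On this event, $\langle\beta,x\rangle^2\le6\delta\chi^2+2\delta r^2/\Lambda$, so (8) is at least $\chi^2/2-7\delta r^2/\Lambda$.

Next, $r=|Dx|\le r/2+\sqrt{8\Lambda}\,\chi$, so $r^2\le32\Lambda\chi^2$. Also $1\le\chi+r|f|\le\chi+r$, so $\chi^2\ge1/(50\Lambda)$. Thus, for every $x$, expression (8) is at least
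$$\chi^2/4\ge1/(200\Lambda)>\delta/\Lambda.\qquad∎$$

### 4.5 First and second moments

Call a solution *good* if it is 1-typical and satisfies (O).

**Proposition 9.** Under the regression model, the following hold.

(i) The expected number of 2-typical solutions is at most poly.

(ii) The expected number of 2-typical solutions that are not good is negligible.

(iii) Let $\mathcal T_h$ be the set of $\theta'$ for which $h$ is 2-typical, and put
$$U(h)=\frac1{R(h)}\int_{\mathcal T_h}e^{|\langle\eta,\eta'\rangle|/\sqrt{\bar\kappa}}\,\phi_{\sigma_t}(Y-X\theta')\,p(d\theta').$$
Then $\mathbb E\sum_{h\text{ good}}U(h)\le\mathrm{poly}$.

*Proof.* By (7) and Lemma 5, the expected number of 2-typical solutions with a property $\mathcal A$ is at most
$$C\sup_z\mathbb E_z[\mathcal D\,\ell(\theta);\ \text{2-typical},\ \mathcal A].$$
Condition on $(\theta,h)$ and tilt $X^\perp$ by $\ell(\theta)$, writing $\tilde{\mathbb P}$ for the tilted law. Lemmas 6 and 7 and Cauchy–Schwarz bound the display by
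$$\mathrm{poly}\cdot\sup_z\mathbb E\Big[e^{5S^2/n-n\Delta^2/10}\,\tilde{\mathbb P}(\mathcal A\mid\theta,h)^{1/2};\ \text{(T1)–(T4) at level 2}\Big].$$
Part (i) now follows from Lemma 4(ii).

For (ii), consider each way of failing to be good.

- Failure of (T1)–(T3) at level 1, or of (O), contributes negligibly by Lemma 4(i), Lemma 4(ii) and Cauchy–Schwarz.
- Failure of (T4) at level 1 gives a factor $e^{-n/4000}$.
- Failure of (T5) at level 1 contributes negligibly by Lemma 8.

For (iii), apply (7) to both $\theta$ and $\theta'$. Lemmas 5–7 bound the expectation by
$$\mathrm{poly}\cdot\mathbb E\big[e^{5S^2/n}\,e^{5S'^2/n}\,e^{\Omega^2/n}\,e^{|\Omega|/\sqrt{\bar\kappa}}\big].$$
This expectation is restricted to the event that both pairs satisfy (T1)–(T3) at level 2 and $(\theta,h)$ satisfies (O). Hölder's inequality with four equal exponents, followed by Lemma 4(ii) and (iii), completes the proof. ∎

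## 5. Finding a solution

### 5.1 Local continuation

**Lemma 10.** There is $Q=\mathrm{poly}$ with the following property. Suppose $|g|^2\le2n$, $h$ is admissible at $(t,s)$, and $|t'-t|+|\log(s'/s)|\le r\le Q^{-3}$.

Then there is exactly one solution $h'$ at $(t',s')$ with $|h'-h|\le s/Q$. It satisfies $|h'-h|\le Qrs$ and is the limit of a computable iteration that contracts by $1/2$. If $h$ is 2-typical, then $|z|^2/(ns^2)$ and every quantity in (T1)–(T5) change by at most $Qr$.

*Proof.* Use the coordinates $(h'/s,t',\log s')$. By (3) and Gronwall's inequality, $M_j\le C\Lambda$ within unit distance of the starting point. Also $|z|\le2s\sqrt n$ and $\cosh t\le2s$ at that point.

It follows that, in this neighborhood, the derivatives of $m/s$, $v$, $M$, $b$ and $z/s$ are at most poly. The same then holds for $G/s$, for its Jacobian in $h$, and for $H$. If (T1) holds at the starting point, it also holds for $u$ and $\eta$.

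At the starting point, the inverse Jacobian is
$$J^{-1}=I-EV^{1/2}H^{-1}V^{1/2},$$
which has norm at most poly. Hence $h'\mapsto h'-J^{-1}G_{t',s'}(h')$ contracts by $1/2$ on a ball of radius $s/\mathrm{poly}$ about $h$. It moves the center by at most $\mathrm{poly}\cdot rs$. The contraction mapping theorem gives all the claims. ∎

### 5.2 The algorithm

Let $t_0=\lceil\log(N^{20}(1+B))\rceil$. Place a square grid of mesh $\tau=1/\mathrm{poly}$ on
$$(t,\log s)\in[0,t_0]\times[-1,t_0+1].$$
Choose $1/\tau$ to be an integer so large that $10\tau\le Q^{-3}$ and $Q\tau\le\delta\gamma/(1000\Lambda)$. The grid has poly points.

The algorithm fails at once if $\|X\|_F^2>2d$ or $|g|^2>2n$. Otherwise it proceeds as follows.

1. At each grid point with $t=t_0$ and $s\ge\sigma_{t_0}/2$, solve (4). Here $v_j\le B^2/s^2$, so $h\mapsto m+X^\top z$ is a global contraction. Keep the solution if it is admissible.
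2. For each kept solution, use Lemma 10 to continue it to the neighboring grid points, including diagonal neighbors. Keep each result that is admissible and new.
3. Return the first kept solution $\hat h$ with $t=0$. Fail if the search is exhausted or if more than $e^{\Lambda}$ solutions are kept.

The running time is $\mathrm{poly}\cdot e^\Lambda$ on every input.

We argue as if the solutions were exact. In fact, $O(\log N)$ iterations give accuracy $sN^{-C}$ for any fixed $C$. This is enough to recognize duplicates and to compute $R$ within a factor 2. It also lets us reject all inadmissible solutions while accepting those that meet the conditions on $h$ with a constant factor to spare. The proof needs nothing more.

**Proposition 11.** W.o.p., the algorithm returns a good solution.

*Proof.* By Proposition 9 and a union bound, w.o.p. every 2-typical grid solution is good, and there are at most $e^\Lambda$ of them. Also, w.o.p.,
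$$\|X\|_F^2\le2d,\quad|\xi|^2\le2n,\quad\big||g|^2/n-1\big|\le0.01,\quad\max_j\frac{n\langle X_j,g\rangle^2}{|g|^2}\le\frac\Lambda4.$$
Work on these events.

*The starting solutions are typical.* Consider a balanced solution with $t=t_0$ and $s\ge\sigma_{t_0}/2$. The quantities $\eta_j$, $v_j$, $1-b$ and $\|H-I\|$ are all $O(N^{-10})$. Moreover $z/|z|=g/|g|+O(N^{-10})$. Since $u=X^\top z/s-\eta$, we get
$$u_j^2\le\Lambda/3,\qquad M_j\le\log2+(|u_j|+1)^2/2,\qquad|\alpha-1|\le0.02.$$
So the solution is 1-typical.

*Every kept solution is good.* By Lemma 10, an admissible continuation of a good solution is 2-typical, and hence good. The claim follows by induction. In particular, the cap $e^\Lambda$ is never exceeded.

*The search reaches $t=0$.* We use Browder's theorem [19]: if $\mathcal K$ is a compact convex subset of Euclidean space and $\Phi:[0,t_0]\times\mathcal K\to\mathcal K$ is continuous, then $\{(t,x):\Phi(t,x)=x\}$ has a connected component meeting both $t=0$ and $t=t_0$.

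Take $\mathcal K=[-B,B]^d\times[e^{-1},e^{t_0+1}]$. For $(x,s)\in\mathcal K$, put $z=(Y-Xx)/b(s)$ and
$$\Phi(t,x,s)=\big(m(x+X^\top z),\ \operatorname{clip}(|z|/\sqrt n)\big),$$
where clip is the projection onto $[e^{-1},e^{t_0+1}]$. A fixed point gives a solution $h=x+X^\top z$. If $s$ is interior, this solution has $|z|^2=ns^2$.

Let $\mathcal C$ be Browder's component, and let $\mathcal C'\subseteq\mathcal C$ consist of the $3/2$-typical points. The set $\mathcal C'$ is closed. It contains the points with $t=t_0$, because there $|z|/\sqrt n$ is within 2% of $\sigma_{t_0}$.

The set $\mathcal C'$ is also open in $\mathcal C$. At a point of $\mathcal C'$, we have $0.8\le\alpha\le1.1$, so $s$ is interior. Continue the solution to the nearest grid point. The result is 2-typical and balanced within $\gamma/2$, so it is good. By Lemma 10, the original point is then $5/4$-typical. Nearby points of $\mathcal C$ are therefore $3/2$-typical.

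Thus $\mathcal C'=\mathcal C$. Since $\mathcal C$ is connected, it contains finite chains from $t=t_0$ to $t=0$ with arbitrarily small steps. Continue each point of such a chain to its nearest grid point. This gives good solutions, balanced within $\gamma/2$. Consecutive ones lie at equal or neighboring grid points and are within $s/Q$ of each other. By the uniqueness in Lemma 10, each is the continuation of the previous one. The first is found in step 1, so the search reaches $t=0$. ∎

### 5.3 Proof of Theorem 1(a)

Put $\hat R=R(\hat h)$, and put $\hat R=0$ if the algorithm fails. The output is always admissible. Apply Lemma 5 with $\Psi=1$ and Lemma 6 with $T=I$, and sum over the grid values of $s$. This gives
$$\mathbb E[\hat R/Z]=\mathbb E_{X,g}\int\hat R\,dy\le\mathrm{poly}.\tag{9}$$
Hence $\hat R\le e^\Lambda Z$ w.o.p.

Given $(X,y,g)$, the true parameter has law $\pi$. By Proposition 11, $\mathbb E[1-\pi(\mathcal T_{\hat h})]$ is therefore negligible, where we take $\mathcal T_{\hat h}=\emptyset$ on failure. So $\pi(\mathcal T_{\hat h})\ge1/2$ w.o.p.

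By Proposition 9(iii), $U(\hat h)\le e^\Lambda$ w.o.p. Since $Z\pi(\mathcal T_{\hat h})\le\hat R\,U(\hat h)$, we obtain
$$e^{-\Lambda}\le Z/\hat R\le2e^\Lambda\qquad\text{w.o.p.}\tag{10}$$
Together with (5), this proves the evidence bound for $\hat q=\nu_{\hat h}$.

On the same events,
$$\int_{\mathcal T_{\hat h}}e^{|\langle\eta,\eta'\rangle|/\sqrt{\bar\kappa}}\,\pi(d\theta')=\frac{\hat R\,U(\hat h)}Z\le e^{2\Lambda}.$$
Let $\theta'$ be a second, independent posterior draw. Since $s^2\le1.25$, Markov's inequality gives $|\langle\theta-\hat m,\theta'-\hat m\rangle|\le4\Lambda\sqrt{\bar\kappa}$ w.o.p.

This inner product is always at most $4dB^2$, and its conditional mean given $(X,y,g)$ is $|\mathbb E[\theta\mid X,y]-\hat m|^2$. W.o.p., the conditional probability of the exceptional event is at most $\varepsilon/(4d)$. The bound on the mean follows. ∎

## 6. Proof of Theorem 1(b)

Let $0\le j<d$ and $x\in\mathbb R^j$. Consider the regression problem with response $y-X_{\le j}x$, design $X_{>j}$ and prior $p_{>j}$, and let $Z_j(x)$ be its evidence. Its effective dimension is at most $\kappa$.

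Run the algorithm of Section 5 on this problem, always with the same $g$, $N$ and $\Lambda$. Let $R_j(x)$ be the resulting weight, and let $q_j(\cdot\mid x)$ be the first factor of the resulting product measure. For $x\in\mathbb R^d$, put $R_d(x)=Z_d(x)=\phi_1(y-Xx)$. When $R_j(x)>0$, define
$$W_j(x,x')=\frac{R_{j+1}(x,x')}{R_j(x)}\,\frac{dp_{j+1}}{dq_j(\cdot\mid x)}(x').$$

Given $(X,y,g)$, call $x\in\mathbb R^d$ *regular* if, along all its prefixes,
$$e^{-2\Lambda}\le Z_j/R_j\le e^{2\Lambda}\qquad\text{and}\qquad W_j\le W_*:=e^{C_2\Lambda}.$$

**Lemma 12.** For a large absolute constant $C_2$, the true $\theta$ is regular w.o.p.

*Proof.* At a prefix of the true $\theta$, the reduced problem follows our model. So the first condition follows from (10).

Fix $j$ and write $i=j+1$. The function $f=Z_{j+1}/Z_j$ is the density, with respect to $p_i$, of $\theta_i$ given $(X,y,\theta_{\le j})$. It remains to show that $f(\theta_i)\,(dp_i/dq_j)(\theta_i)\le e^{C\Lambda}$ w.o.p.

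Let $f^\circ$ be the density of $\theta_i$ given $X$, $y$ and all the other coordinates. Then $\mathbb E[f(\theta_i)/f^\circ(\theta_i)]=1$, so $f(\theta_i)\le e^\Lambda f^\circ(\theta_i)$ w.o.p.

Let $I=[\theta_i-10\sqrt\Lambda,\theta_i+10\sqrt\Lambda]$. W.o.p., $|X_i|^2\le2$ and $|\langle X_i,\xi\rangle|\le\sqrt\Lambda$. On this event,
$$\frac1{f^\circ(\theta_i)}=\int e^{(x-\theta_i)\langle X_i,\xi\rangle-|X_i|^2(x-\theta_i)^2/2}\,p_i(dx)\ge e^{-C\Lambda}p_i(I).$$

On the other hand, (T1), (2) and Chebyshev's inequality give $q_j(I)\ge1/2$. Therefore
$$\frac{dp_i}{dq_j}(\theta_i)=e^{u_i^2/2}\int e^{-w^2/2}\,dp_i\le2e^\Lambda p_i(I).$$
Multiplying these bounds proves the lemma. ∎

**The sampler.** Grow a random tree from the empty prefix. A node $x$ at depth $j<d$ with $R_j(x)>0$ has children $(x,x')$, where the points $x'$ form a Poisson process with intensity
$$W_j(x,x')\,\mathbf 1\{W_j(x,x')\le W_*\}\,q_j(dx'\mid x).$$
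To simulate it, draw a Poisson$(W_*)$ number of proposals from $q_j$ and thin them.

Grow $J=\lceil e^{5\Lambda}\rceil$ independent trees, and return a uniformly chosen node of depth $d$. We call such nodes *leaves*. Return $0$ if there are none.

**Accuracy.** Condition on $(X,y,g)$ and put $\mu=Z/R_0$. The product of the intensities along a path telescopes. Hence the intensity measure of the leaves of one tree is at most $\mu\pi$, with equality on the regular set. Likewise, a node $x$ at depth $j$ has at most $Z_j(x)/R_j(x)$ leaves below it in expectation.

Apply Mecke's formula for Poisson processes at each depth. On the regular set, it gives
$$\mathbb P(\text{output}\in dx)\ge J\mu\,\pi(dx)\,\mathbb E[1/L_x].$$
Here $L_x$ counts the leaf $x$, the leaves of $d$ independent trees grown from its proper prefixes, and the leaves of the other $J-1$ trees.

For regular $x$, we have $\mathbb EL_x\le1+de^{2\Lambda}+J\mu$ and $J\mu\ge e^{3\Lambda}$. By Jensen's inequality, the output law is at least $(1-2de^{-\Lambda})\pi$ on the regular set. By Lemma 12, the expected $\pi$-mass of the complement is negligible. So the expected total variation error is negligible.

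**Running time.** The expected number of nodes at depth $j$ in one tree is at most $\bar R_j/R_0$, where $\bar R_j=\int R_j(x)\,p_{\le j}(dx)$. By (9) and translation invariance of Lebesgue measure,
$$\mathbb E[\bar R_j/Z]=\mathbb E_{X,g}\int\bar R_j\,dy\le\mathrm{poly}.$$
Combining this with (10) shows that, w.o.p. over $(X,y,g)$, a tree has at most $e^{3\Lambda}$ nodes in expectation.

The expected number of calls to the algorithm of Section 5 is then at most $2JW_*e^{3\Lambda}$. Abort after $JW_*e^{4\Lambda}$ calls, which adds a negligible error. The total time is $\mathrm{poly}\cdot e^{C\Lambda}=N^{O(1)}$. Averaging over $g$ and applying Markov's inequality completes the proof. ∎

## 7. Proof of Theorem 2

The classes of priors in the theorem are invariant under scaling, so take $s=1$. By (2), $K(\lambda\eta)\le C\lambda^2(1+M)\eta^2$. With (1) and (2), this gives $\kappa(p_j)\le C$ for every prior.

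Now let $p_j=(1-q)\delta_0+q\mu$, and put $L^2=8\log(e/q)$. Let $\theta'$ be a posterior draw. Both $h-\theta$ and $h-\theta'$ are standard normal, so $\theta-\theta'$ is sub-Gaussian. By exchangeability,
$$\mathbb Ev=\tfrac12\mathbb E(\theta-\theta')^2\le\mathbb E[(\theta-\theta')^2;\theta\ne0]\le CqL^2.\tag{11}$$

It remains to bound $\mathbb EK(\lambda\eta)$ for $|\lambda|\le1/20$. Let $\rho_\mu,m_\mu,v_\mu$ refer to the prior $\mu$, and let $\omega(h)$ be the posterior probability of the slab. Then
$$m=\omega m_\mu,\qquad v=\omega v_\mu+\omega(1-\omega)m_\mu^2,$$
$$\omega'=\omega(1-\omega)m_\mu,\qquad(1-q)\phi_1\omega=q\rho_\mu(1-\omega).$$
We also use
$$K(r)\le|r|\int_{|x-h|\le|r|}v(x)\,dx.\tag{12}$$

Let $\mathcal E=\{u^2+M\le L^2\}$. By (1), $\mathbb P(\mathcal E^c)\le Cq^2$. So, by Cauchy–Schwarz, $\mathcal E^c$ contributes at most $C\lambda^2q$. On $\mathcal E$, we have $|\eta|\le3L$.

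When $\theta$ comes from the spike, $\eta=-m$. The contribution of the spike on $\mathcal E$ is thus at most
$$C\lambda^2L^2\int(1-q)\phi_1m^2\,dh=C\lambda^2L^2q\int\rho_\mu\,\omega(1-\omega)m_\mu^2\,dh,\tag{13}$$
where both integrals are over $\{h:h^2+M\le L^2\}$.

**Arbitrary slab.** The last integrand in (13) is at most $v=m'$. The function $m$ is nondecreasing, and $|m|\le3L$ on the domain of integration. So (13) is at most $C\lambda^2qL^3$.

For the slab, fix $\theta$. By (1) and (2), $K(r)\le(|r|+\sqrt M)^2$. On $\mathcal E$, convexity therefore gives $|m(h+r)-m(h)|=|K'(r)|\le9L$ for $|r|\le L$.

Apply (12) with $r=\lambda\eta$. Every point $x$ that occurs in the integral on $\mathcal E$ satisfies $|m(x)-\theta|\le12L$. The integral of $v=m'$ over all such points is at most $24L$. The density of $h$ given $\theta$ is at most 1. By Fubini's theorem, the slab contributes at most
$$q\cdot3|\lambda|L\cdot6|\lambda|L\cdot24L=C\lambda^2qL^3.$$

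**Symmetric log-concave slab.** The Brascamp–Lieb inequality gives $v_\mu\le1$. Since $m_\mu$ is odd, $m_\mu(h)$ lies between $0$ and $h$. Hence $\omega$ is even and nondecreasing in $|h|$, and
$$|\eta|\le|h|+|u|,\qquad v(x)\le1+(1-\omega(x))x^2.$$
The density $\rho_\mu$ is symmetric and unimodal, so $\rho_\mu(h)\le1/(2|h|)$.

The last integrand in (13) is now $\rho_\mu|m_\mu||\omega'|\le|\omega'|/2$. So the spike contributes at most $C\lambda^2qL^2$. For the slab there are three cases.

*Case $|u|>|h|$.* Here $K(\lambda\eta)\le C\lambda^2u^2(1+u^2)$, which contributes at most $C\lambda^2q$.

*Case $|u|\le|h|\le L$.* Here $|\eta|\le2|h|$. By (12), the bound on $\rho_\mu$ and Fubini's theorem, the contribution is at most
$$q|\lambda|\int_{|h|\le L}\int_{|x-h|\le2|\lambda h|}v(x)\,dx\,dh\le Cq\lambda^2L\int_{-2L}^{2L}v(x)\,dx\le Cq\lambda^2L^2.$$

*Case $|u|\le|h|$ and $|h|>L$.* Here $|\lambda\eta|\le|h|/10$, so
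$$K(\lambda\eta)\le\lambda^2\eta^2+C\lambda^2h^4\big(1-\omega(0.9h)\big).$$
The first term is handled by (11). For the second,
$$q\rho_\mu(h)\big(1-\omega(0.9h)\big)\le q\rho_\mu(0.9h)\big(1-\omega(0.9h)\big)\le\phi_1(0.9h),$$
and $\int_{|h|>L}h^4\phi_1(0.9h)\,dh\le Cq$.

Altogether, $\mathbb EK(\lambda\eta)\le C\lambda^2qL^2$. ∎

## 8. The barrier below $k\log(d/k)$

Improving the leading term of Corollary 3 by more than a constant factor would give a new algorithm for sparse recovery.

Take the Gaussian slab with $q_j=k/d$, and suppose $k\to\infty$ and $8k\le n\le d$. A given column lies within $r$ of the span of $4k-1$ given others with probability at most $(r\sqrt n)^{4k+1}$. By a union bound with $r=d^{-3}$, every set of $4k$ columns has least singular value at least $d^{-4}$, with probability tending to one.

Also with probability tending to one, both $\theta$ and a posterior draw $\theta'$ are $2k$-sparse and have residual norm at most $2\sigma\sqrt n$. Hence $|\theta-\theta'|\le4\sigma\sqrt n\,d^4$. For polynomially small $\sigma$, a posterior sampler therefore recovers $\theta$ to polynomial accuracy.

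To my knowledge, no polynomial-time algorithm achieves this from $o(k\log(d/k))$ Gaussian measurements. Gamarnik and Zadik [20] give evidence of hardness for the analogous problem with binary signals. No unconditional lower bound is claimed here.

## References

1. Y. Yang, D. Pati, A. Bhattacharya. α-variational inference with statistical guarantees. arXiv:1710.03266.
2. K. Ray, B. Szabó. Variational Bayes for high-dimensional linear regression with sparse priors. arXiv:1904.07150.
3. Q. Huang, H. Zhang, H. Zhang. A structured variational Bayes method for sparse linear regression: theory and computation. arXiv:2612.04907.
4. M. Celentano, Z. Fan, L. Lin, S. Mei. Mean-field variational inference with the TAP free energy: geometric and statistical properties in linear models. 2023.
5. J. Liu, Z. Yu. TAP accuracy below the fluctuation scale and universal posterior geometry in spherical linear models. arXiv:2609.20577.
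6. Y. Yang, M. Wainwright, M. Jordan. On the computational complexity of high-dimensional Bayesian variable selection. arXiv:1505.07925.
7. A. Montanari, Y. Wu. Provably efficient posterior sampling for sparse linear regression via measure decomposition. 2024.
8. S. Kumar, P. Sarkar, K. Tian, Y. Zhu. Spike-and-slab posterior sampling in high dimensions. COLT 2025; arXiv:2503.02798.
9. S. Kumar, P. Sarkar, K. Tian, Y. Zhu. High-magnetization sampling at low temperatures: Ising models and Bayesian sparse linear regression. arXiv:2609.08873.
10. F. Krzakala, A. Manoel, E. Tramel, L. Zdeborová. Variational free energies for compressed sensing. ISIT 2014.
11. Z. Fan, S. Mei, A. Montanari. TAP free energy, spin glasses, and variational inference. arXiv:1808.07890.
12. M. Celentano, Z. Fan, S. Mei. Local convexity of the TAP free energy and AMP convergence for $\mathbb Z_2$-synchronization. *Ann. Statist.*, 2023.
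13. E. Bolthausen. A Morita type proof of the replica-symmetric formula for SK. 2018.
14. E. Davies, H. Lee, J. S. Sandhu, J. Shi. Potential Hessian ascent III: sampling the Sherrington–Kirkpatrick model at $\beta<1/2$. arXiv:2605.03718.
15. A. Sinclair, M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. *Inform. and Comput.*, 1989.
16. D. Aldous, U. Vazirani. "Go with the winners" algorithms. FOCS 1994.
17. J.-M. Azaïs, M. Wschebor. *Level Sets and Extrema of Random Processes and Fields.* Wiley, 2009.
18. Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$. *Geometric Aspects of Functional Analysis*, 1988.
19. F. Browder. On continuity of fixed points under deformations of continuous mappings. *Summa Brasil. Math.*, 1960.
20. D. Gamarnik, I. Zadik. Sparse high-dimensional linear regression. Estimating squared error and a phase transition. *Ann. Statist.*, 2022.
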